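\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\vrbar}{\overline{\varrho}}
\newcommand{\eps}{\varepsilon}

\title{Even powers represented by binary forms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

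\begin{document}

\maketitle

\renewcommand{\abstractname}{Abstract.}

\begin{abstract}
For every even $m\geq 4$ we give an algorithm that finds all coprime solutions of $F(X,Y)=Z^m$ whenever the binary form $F$ has sufficiently many simple rational zeroes. This makes the Darmon--Granville theorem effective for these equations.

For $m=2$ we do the same for an explicit Zariski dense set of forms of each even degree $\geq 6$. In particular we obtain an effective form of Faltings' theorem on a Zariski dense set of genus two curves over $\Q$.

The results are unconditional and assume nothing about Mordell--Weil ranks.
\end{abstract}

\section{Introduction.}

Let $F\in\Z[X,Y]$ be a binary form. A solution in integers of
\begin{equation}\label{the equation}
F(X,Y)=Z^m
\end{equation}
is \emph{proper} if $\gcd(X,Y)=1$. Darmon and Granville \cite{darmon-granville} showed that there are only finitely many proper solutions as soon as $F$ has more than $\frac{2m}{m-1}$ simple zeroes. Their argument passes through Faltings' theorem \cite{faltings}, so it gives no way of finding the solutions. When $m=2$ and $\deg F$ is even, finding them amounts to finding the rational points of a hyperelliptic curve.

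Modularity can bound the height of a solution if one can attach to it an abelian variety of bounded conductor which also appears in the Jacobian of a Shimura curve. There are two obstacles. The abelian variety must give a two-dimensional Galois representation of a totally real field, whereas descent on \eqref{the equation} extracts roots and usually leaves the totally real numbers. And when that field has even degree, the representation is found on a Shimura curve only if it is square-integrable at some finite place.

We deal with the first obstacle by extracting roots only in ways that respect every real embedding. For the most part these are square roots of totally positive numbers, and $m$-th roots of numbers whose conjugates all lie on the unit circle. We deal with the second by attaching several abelian varieties to each solution, and showing that at least one of them is supercuspidal above a prime chosen in advance.

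\subsection{Main theorems.}

\begin{thm}\label{even powers}
Let $m\geq 4$ be even. Then: there are an integer $k(m)$ and an algorithm which, given a binary form $F\in\Z[X,Y]$ with at least $k(m)$ simple zeroes in $\PP^1(\Q)$, terminates and lists all proper solutions of $F(X,Y)=Z^m$.
\end{thm}

The rational zeroes may be in any position, and the remaining factor of $F$ is arbitrary. Homogenizing a polynomial to a degree divisible by $m$ gives the following.

\begin{cor}[Theorem \ref{even powers}, for curves.]
Let $m\geq 4$ be even. Let $f\in\Q[x]$ have at least $k(m)$ simple rational roots. Then: the heights of the rational points of $y^m=f(x)$ are bounded by a computable function of $f$.
\end{cor}

For $m=2$ we need the zeroes to satisfy some arithmetic conditions. Write
$$[r_1,r_2,r_3,r_4]:=\frac{(r_4-r_1)(r_3-r_2)}{(r_3-r_1)(r_4-r_2)}=1-\frac{(r_2-r_1)(r_4-r_3)}{(r_3-r_1)(r_4-r_2)}.$$

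\begin{defn}\label{frame}
A quadruple $(r_1,r_2,r_3,r_4)$ of distinct simple rational roots of $F(T,1)$ is a \emph{frame} of $F$ if there is a prime $p\equiv 7\pmod 8$ such that:
\begin{enumerate}
\item the $r_i$ are $p$-integral, $r_1\equiv r_2\not\equiv r_3\equiv r_4\pmod p$, and $\ord_p\big((r_2-r_1)(r_4-r_3)\big)$ is odd,
\item $[r_1,r_2,r_3,r_4]=\kappa^4$ for a positive rational number $\kappa\equiv 1\pmod p$,
\item $F(T,1)=p\cdot H(T)\prod_i(T-r_i)$, where $H\in\Z_{(p)}[T]$ and $H(r_1)H(r_3)\not\equiv 0\pmod p$.
\end{enumerate}
A form $F$ of even degree is \emph{framed} if $F(T,1)$ has simple rational roots $a_1<\cdots<a_6$ such that $(a_6,a_1,a_3,a_4)$ and $(a_2,a_3,a_4,a_5)$ are frames and $F(T,1)<0$ for real $T\notin[a_1,a_6]$.
\end{defn}

\begin{thm}\label{squares}
There is an algorithm which, given a framed form $F$, terminates and lists all proper solutions of $F(X,Y)=Z^2$.
\end{thm}

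These conditions place no algebraic constraint on $F$.

\begin{cor}\label{density}
Let $g\geq 2$. Then: the framed forms are Zariski dense in the space of binary forms of degree $2g+2$. Hence a single algorithm computes $C(\Q)$ for a set of curves $C/\Q$ which is Zariski dense in the moduli space of hyperelliptic curves of genus $g$. For $g=2$ this set is Zariski dense in $M_2$.
\end{cor}

All of these curves have rational points. The set we construct is stable under quadratic twist by every positive integer prime to $7\cdot 23$.

\subsection{Remarks.}

We do not make the Darmon--Granville theorem effective in full. Odd exponents and forms with few rational zeroes remain open, as does the general form when $m=2$. We have not tried to make $k(m)$ small, and the algorithms are not practical.

The height bounds of Demjanenko--Manin, Checcoli--Veneziano--Viada \cite{cvv} and Garcia-Fritz--Pasten \cite{gfp} require a Mordell--Weil rank to be small, as does Chabauty's method. The algorithm of Alp\"oge--Lawrence \cite{alpoge-lawrence} applies to every curve, but its termination depends on the Hodge, Tate and Fontaine--Mazur conjectures.

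Modularity over $\Q$ was used to bound heights by Murty--Pasten \cite{murty-pasten} and von K\"anel \cite{von-kanel}. The closest work to ours is that of Alp\"oge \cite{alpoge}, who treats curves mapping to a Hilbert modular variety over a totally real field of odd degree, for example $x^6+4y^3=a^2$. The plan of the proof of Proposition \ref{listing} is his: list the residual representations, compute a field of potential modularity for each, descend, and compare with a Shimura curve. Our curves are not assumed to map to a Hilbert modular variety, and our fields generally have even degree. That a local condition can stand in for odd degree is well known (see Corollary 1.1.2 of Snowden's \cite{snowden}); the difficulty is to secure that condition for \emph{every} solution.

Attaching hypergeometric Galois representations to solutions goes back to Darmon \cite{darmon}. For $m=6$ our family is the one of \cite{dflst} used in \cite{alpoge}. In general its exponents are those of a standard Hodge class on a Fermat surface \cite{aoki-shioda}. The monodromy is not required to be Fuchsian, so we are not confined to the finite list of triangle groups in Calegari--Chen's \cite{calegari-chen}. The idea of raising ramification by passing to an \'etale cover and then to a quotient is due to Bogomolov--Tschinkel \cite{bogomolov-tschinkel} (see also Poonen's \cite{poonen}), who work over $\Qbar$. What is new here is a totally real construction of this kind, together with control of one completion of the resulting field.

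\section{Preliminaries.}

We fix embeddings $\Qbar\hookrightarrow\Qbar_p$ for all $p$, and write $G_K$ for the absolute Galois group of a field $K$. We will often use the effective form of Hermite's theorem: the number fields of bounded degree unramified outside a given finite set can be listed.

\subsection{Orders of contact.}

Let $S$ be a finite set of primes and let $\Q_S$ be the maximal extension of $\Q$ unramified at all primes outside $S$. Let $\ord$ be a valuation of $\Qbar$ above a prime $p\notin S$, normalized by $\ord(p)=1$. It is integer-valued on $\Q_S^\times$. For distinct $x,a\in\PP^1(\Qbar)$, written in homogeneous coordinates that are primitive for $\ord$, put
$$\langle x,a\rangle:=\ord(x_0a_1-x_1a_0).$$
Thus $\langle x,a\rangle=\max(0,\ord(x-a))$ when $a$ is integral, and $\langle x,\infty\rangle=\max(0,-\ord x)$. We say that $x$ is \emph{$e$-divisible at $a$} if $\langle x,a\rangle\in e\Z$ for all such $\ord$.

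A M\"obius transformation is \emph{good} if it is given by a matrix of $S$-integers of $\Q_S$ whose determinant is an $S$-unit. Good transformations preserve $\langle\cdot,\cdot\rangle$. Any given transformation over $\Qbar$ becomes good after a computable enlargement of $S$.

\begin{lem}\label{contact}
Let $d\geq 1$ have all its prime factors in $S$. Let $y\in\Qbar^\times$ and let $a$ be an $S$-unit with $y^d\neq a^d$. Then:
\begin{enumerate}
\item $\langle y^d,0\rangle=d\langle y,0\rangle$ and $\langle y^d,\infty\rangle=d\langle y,\infty\rangle$,
\item $\langle y^d,a^d\rangle=\sum_{\zeta\in\mu_d}\langle y,\zeta a\rangle$, and at most one summand is nonzero,
\item if $y^d\in\Q_S$ is $d$-divisible at $0$ and $\infty$, then $y\in\Q_S$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim is clear. For the second, factor $y^d-a^d$ and note that the $\zeta a$ have distinct reductions. The third is Kummer theory.
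\end{proof}

\begin{lem}\label{forms}
Let $a\in\PP^1(\Q)$ be a simple zero of $F$. Then: there is a computable $S$ such that $X/Y$ is $m$-divisible at $a$ for every proper solution of \eqref{the equation} with $Z\neq 0$.
\end{lem}

\begin{proof}
Write $F=\Lambda\cdot G$ with $\Lambda$ the primitive linear form vanishing at $a$, and let $S$ contain the primes dividing the resultant of $\Lambda$ and $G$. If $p\notin S$ divides $\Lambda(X,Y)$ then it does not divide $G(X,Y)$, so $\langle X/Y,a\rangle=\ord_p\Lambda(X,Y)=m\ord_pZ$.
\end{proof}

\subsection{A totally real parameter.}

Every even integer $\geq 4$ is divisible by $4$ or by $2q$ for some odd prime $q$. From now on $m$ denotes $4$ or $2q$, and $S$ contains the primes dividing $m$.

Call $t\in\Q_S-\{0,1\}$ \emph{admissible} if it is totally real, $2m$-divisible at $0$ and $\infty$, and $m$-divisible at $1$. Put
$$\theta(z):=-\left(\frac{z-1}{z+1}\right)^2,$$
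so that $\theta(z^{-1})=\theta(z)$ and $\theta(-z)=\theta(z)^{-1}$. Note that $\theta(\sqrt{-1})=1$.

\begin{lem}\label{parameter}
Let $s\in\Q_S-\{1\}$ be totally positive. Let $c\in\Q_S$ be totally negative, with $c$ and $1-c$ both $S$-units. Suppose that $s$ is $2$-divisible at $0$ and $\infty$, and $m$-divisible at $1$ and $c$. Choose $u,\gamma,z\in\Qbar$ with
$$u^2=s,\qquad \gamma^2=c,\qquad z^m=w:=\frac{(u-\gamma)(1+\gamma)}{(u+\gamma)(1-\gamma)}.$$
Then:
\begin{enumerate}
\item For each $\zeta\in\mu_m-\{\pm1\}$, the number $t:=\theta(z)/\theta(\zeta)$ is admissible, of degree at most $4m^2[\Q(s,c):\Q]$. From $t$ and $c$ one can compute a finite set containing $s$.
\item Let $K/\Q_p$ be a finite extension containing $s$ and $c$. If $|s-1|_p$ and $|c|_p$ are small enough in terms of $p$ and $m$, then $u$ and $z$ can be chosen so that
$$\theta(z)\in K\qquad\text{and}\qquad|\theta(z)|_p=|4c/m^2|_p.$$
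When $p\nmid m$ it is enough that $|s-1|_p<1$ and $|c|_p<1$.
\end{enumerate}
\end{lem}

\begin{proof}
We apply Lemma \ref{contact} three times. First, $u,\gamma\in\Q_S$, and $u$ is $m$-divisible at $\pm1$ and $\pm\gamma$. The map $u\mapsto w$ is good and sends $\gamma,-\gamma,1$ to $0,\infty,1$, so $w$ is $m$-divisible at these three points. Second, it follows that $z\in\Q_S$ and that $z$ is $m$-divisible at every point of $\mu_m$. Third, it follows that $\theta(z)$ is $2m$-divisible at $0$ and $\infty$, and $m$-divisible at the $S$-unit $\theta(\zeta)$.

Under every complex embedding $u$ is real and $\gamma$ is purely imaginary. So $|w|=1$, hence $|z|=1$, hence $\theta(z)$ is real. Thus $t$ is totally real. Since $u\neq 1$ we have $z\notin\mu_m$, so $t\neq 0,1,\infty$. The degree bound is clear. Finally $t$ determines $z$ up to finitely many possibilities, and $z$ and $\gamma$ determine $u$.

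For the second part, take $u\in K$ to be the square root of $s$ near $-1$. Then
$$w-1=\frac{2\gamma(u-1)}{(u+\gamma)(1-\gamma)}$$
has absolute value $|4\gamma|_p$. Take $z$ to be the $m$-th root of $w$ given by the binomial series. Then $|z-1|_p=|4\gamma/m|_p$ and $|z+1|_p=|2|_p$, which gives the value of $|\theta(z)|_p$. An element of $G_K$ sends $\gamma$ to $\pm\gamma$, hence $w$ to $w^{\pm1}$, hence $z$ to $z^{\pm1}$. It therefore fixes $\theta(z)$.
\end{proof}

\subsection{A hypergeometric family.}\label{family}

Put $(N,n):=(8,8)$ if $m=4$, and $(N,n):=(2q,q)$ if $m=2q$. Let $E:=\Q(\mu_N)=\Q(\mu_n)$, with maximal real subfield $E^+$. Let $U:=\PP^1-\{0,1,\infty\}$, and let $X_t$ be the smooth projective model of
$$y^N=x^{N/2}(x-1)^{N/2+1}(x-t).$$
These are tame covers of the line branched along four disjoint sections, so they form a smooth proper family over $U_{\Z[1/N]}$. Let $P_t$ be the abelian subvariety of $\Jac X_t$ on which $\mu_N$ acts through faithful characters.

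The exponents at $0,1,t,\infty$ are $\frac N2,\frac N2+1,1,-2$ modulo $N$. Let $0<j<N/2$ be prime to $N$. After multiplication by $j/N$ the exponents have fractional parts
$$\tfrac12,\qquad\tfrac12+\tfrac jN,\qquad\tfrac jN,\qquad 1-\tfrac{2j}N,$$
which sum to $2$. The same sum is obtained for $-j$. By the Chevalley--Weil formula, \emph{every} faithful character of $\mu_N$ therefore occurs exactly once in $H^0(X_t,\Omega^1)$. In particular $H_1(P_t,\Q)$ has dimension $2$ over $E$.

The periods of one faithful eigenspace are the Euler integrals $\int dx/y$. They satisfy the hypergeometric equation with local exponents
$$\{0,\tfrac12-\tfrac1N\}\text{ at }0,\qquad\{0,\tfrac12-\tfrac2N\}\text{ at }1,\qquad\{\tfrac1N,\tfrac2N\}\text{ at }\infty,$$
and the other faithful eigenspaces are its Galois conjugates. No exponent difference is an integer. So the local monodromies of $P_t$ at $0,1,\infty$ are semisimple, of orders dividing $2m,m,2m$. The one at $0$ has projective order $n$ on each eigenspace.

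\begin{lem}\label{reduction and height}
Let $t\in U(\Qbar)$. Then:
\begin{enumerate}
\item if $t$ is admissible, the $\ell$-adic Tate module of $P_t/\Q(t)$ is unramified outside $S\cup\{\ell\}$,
\item $h(t)\ll_N\max(1,h(\Jac X_t))$, where $h(\Jac X_t)$ is the stable Faltings height.
\end{enumerate}
\end{lem}

\begin{proof}
The Tate modules form a lisse sheaf on $U_{\Z[1/N\ell]}$. By Abhyankar's lemma, inertia at a prime where $t$ reduces to $a\in\{0,1,\infty\}$ acts through powers of $\tau_a^{\langle t,a\rangle}$, with $\tau_a$ the local monodromy at $a$ (see \cite{beckmann} and Section 3 of \cite{darmon-granville}). This gives the first claim.

A curve of genus $\geq2$ has finitely many automorphisms, so it is isomorphic to $X_t$ for only finitely many $t$. By Torelli's theorem $t\mapsto\Jac X_t$ is a nonconstant map to the Siegel moduli space. The second claim now follows from the comparison of the theta and Faltings heights \cite{pazuki}.
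\end{proof}

Let $\ell\nmid N$ be a prime, let $\mathcal O:=\Z_\ell[\mu_N]\subseteq\Qbar_\ell$, and let $\eps$ be the $\ell$-adic cyclotomic character. Let $W$ and $W'$ be the summands of $T_\ell(\Jac X_t)\otimes\mathcal O$ on which $\mu_N$ acts by a fixed faithful character and by its inverse. They are free of rank two, and the Weil pairing $e$ puts them in perfect duality. Fix an isomorphism $\wedge^2W\cong\mathcal O$, and define an isomorphism $\iota:W'\to W$ by
$$e(w,w')=w\wedge\iota w'.$$

The group $\pi_1(U_E)$ preserves $W$ and $W'$, while the other coset of $\pi_1(U_{E^+})$ exchanges them. The map $\iota$ sends a line of $W'$ to its annihilator in $W$, and the whole group respects annihilators. We therefore get a homomorphism
$$\varrho:\pi_1(U_{E^+})\to\PGL(W),$$
sending $g$ to the class of $g|_W$ if $g\in\pi_1(U_E)$, and to the class of $\iota\circ g|_W$ otherwise. We write $\vrbar$ for its reduction, and $\varrho_t,\vrbar_t$ for the specializations at $t$.

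\subsection{Local irreducibility.}

Given a prime $p$, we always take $\ell$ to be the least prime with $\ell>N$ and $\ell\equiv-1\pmod{8p}$. Let $K/\Q_p$ be a finite extension containing $E^+$. Call $t\in U(K)$ \emph{irreducible over $K$} if $\vrbar_t(G_K)$ has no fixed point in $\PP^1(\Fbar_\ell)$.

\begin{lem}\label{local}
Suppose that $\mu_N\not\subseteq K$. Then:
\begin{enumerate}
\item There is a $\delta>0$ with the following property. If $t,t'\in K^\times$ satisfy $|t|_p,|t'|_p<\delta$, and $t/t'$ is not an $n$-th power in $K(\mu_N)$, then at least one of $t,t'$ is irreducible over $K$.
\item If $p\nmid N$, then every $t\in K^\times$ whose normalized valuation is positive and not divisible by $n$ is irreducible over $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Restrict $\vrbar$ to $G_{K((T))}=\widehat\Z(1)\rtimes G_K$. The first factor maps onto a cyclic group of order $n$, which we identify with $\mu_n$. It has two fixed points on $\PP^1(\Fbar_\ell)$. Write $\vrbar_0$ for the restriction to the second factor. Since $E^+\subseteq K$, the element $\vrbar_0(g)$ centralizes $\mu_n$ if $g\in G_{K(\mu_N)}$, and inverts it otherwise. As $n>2$, it fixes the two points in the first case and exchanges them in the second.

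Pull the finite \'etale cover defined by $\vrbar$ back along $T=\tau^n$. It extends to an \'etale cover at $\tau=0$, and so it is constant on a small $p$-adic disc about that point. Hence, for small $t$ and up to conjugacy,
\begin{equation}\label{near zero}
\vrbar_t(g)=\frac{g(t^{1/n})}{t^{1/n}}\cdot\vrbar_0(g)\qquad(g\in G_K).
\end{equation}
If $p\nmid N$, then by Abhyankar's lemma the pullback is \'etale over $\mathcal O_K[[\tau]]$. In that case \eqref{near zero} holds whenever $|t|_p<1$, and $\vrbar_0$ is unramified.

By \eqref{near zero}, $\vrbar_t(G_{K(\mu_N)})$ lies in the torus fixing our two points. If it is nontrivial then it has no other fixed point. The rest of $G_K$ exchanges the two points, so $t$ is then irreducible over $K$. In the first part, the restrictions of $\vrbar_t$ and $\vrbar_{t'}$ to $G_{K(\mu_N)}$ differ by the Kummer character of $t/t'$, so they are not both trivial. In the second part, the restriction of $\vrbar_t$ is ramified.
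\end{proof}

\subsection{Modularity.}

Let $L$ be a totally real field. A representation $r:G_L\to\GL_2(\Qbar_\ell)$ has \emph{weight two} if it is unramified almost everywhere, $\eps^{-1}\det r$ has finite order, and $r$ is de Rham above $\ell$ with the same labelled Hodge--Tate weights as the Tate module of an elliptic curve. \emph{Modular} will mean attached to a Hilbert newform of parallel weight two.

\begin{thm}\label{modularity}
Let $\ell\geq7$. Let $\rbar:G_L\to\GL_2(\Fbar_\ell)$ be totally odd, and irreducible on $G_{L(\mu_\ell)}$. Then:
\begin{enumerate}
\item \emph{(Taylor \cite{taylor-fm}; Theorem 5.1.1 of Snowden's \cite{snowden}.)} There is a finite totally real Galois extension $L'/L$ such that $\rbar|_{G_{L'}}$ is modular and is irreducible on $G_{L'(\mu_\ell)}$.
\item \emph{(Kisin, Gee, Barnet-Lamb--Gee--Geraghty; see Th\'eor\`eme 3.2.2 of Breuil--Diamond's \cite{breuil-diamond}.)} For any such $L'$, every weight two lift of $\rbar|_{G_{L'}}$ is modular.
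\end{enumerate}
\end{thm}

Alp\"oge observed in Section 4 of \cite{alpoge} that such an $L'$ can be computed from $\rbar$. One way is to search through all $L'$ and all newforms over $L'$, which can be computed by \cite{dembele-voight}. Each candidate can be tested in finite time. Indeed, by Hermite's theorem the two residual representations factor through a computable finite Galois group, and it suffices to compare characteristic polynomials at one Frobenius element in each conjugacy class.

\subsection{Shimura curves and their isogeny factors.}

\begin{lem}\label{shimura}
Let $B$ be a quaternion algebra over a totally real field $L\neq\Q$, split at exactly one real place. Let $\mathcal S$ be the associated Shimura curve at a given torsion-free principal congruence level. Then: one can compute a finite list of curves over $\Qbar$ which contains every geometric component of $\mathcal S$.
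\end{lem}

\begin{proof}
Shimizu's volume formula bounds the genus of the components. The Hecke correspondence at a prime $\mathfrak q$ not dividing the level or the discriminant places each component $Y$ in a diagram $Y\leftarrow Y''\to Y'$ of \'etale maps of degree $\mathrm{Nm}\,\mathfrak q+1$. The Fuchsian groups of $Y$ and $Y'$ together generate a dense subgroup of $\mathrm{PSL}_2(\R)$. No nonzero quadratic differential is invariant under both, so the diagram has no nontrivial deformation (cf.\ Mochizuki's \cite{mochizuki}).

Diagrams of \'etale maps of this degree between tricanonically embedded curves of bounded genus are parametrized by a constructible set, which can be computed by elimination theory. The isomorphism class of $Y$ is constant along any irreducible component through our diagram. So it suffices to take one algebraic point from each irreducible component.
\end{proof}

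\begin{lem}[Cf.\ \cite{von-kanel} and Lemma 3.2 of \cite{alpoge}.]\label{factors}
Let $J$ be a given abelian variety over a number field, and let $D\geq1$. Then: one can compute an upper bound for $h(A)$, valid for every geometric isogeny factor $A$ of $J$ which is defined over a number field of degree at most $D$.
\end{lem}

\begin{proof}
All endomorphisms of $A\times J$ are defined over its $3$-division field (Silverberg \cite{silverberg}), which has bounded degree. Over that field $J$ is isogenous to some $A\times A'$. Theorem 1.4 of Gaudron--R\'emond's \cite{gaudron-remond} bounds the least degree of such an isogeny explicitly in terms of $\dim J$, $h(J)$ and the degree of the field. This bounds $h(A)+h(A')$ from above. Bost's inequality (Corollary 8.4 of \cite{gaudron-remond-periods}) bounds $h(A')$ from below in terms of $\dim A'$.
\end{proof}

\section{Listing the parameters.}

\begin{prop}\label{listing}
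Fix $m$. There is an algorithm which, given $S$, an integer $D$ and a prime $p$, outputs a finite set containing every admissible $t$ of degree at most $D$ which is irreducible over some finite extension of $\Q_p$ containing $E^+(t)$.
\end{prop}

\begin{proof}
Let $L$ be the compositum of $E^+(t)$ with a fixed real quadratic field in which $p$ splits. By Hermite's theorem $L$ lies in a computable finite list, so we may fix it. By hypothesis $L$ has a place $v\mid p$ such that $\vrbar_t(G_{L_v})$ has no fixed point. Let $M:=L(\mu_N)$, and let $\rho$ be the representation of $G_M$ on $W$. By Lemma \ref{reduction and height} it is unramified outside $S\cup\{\ell\}$.

\medskip\noindent\emph{Step 1: descent to $L$.} Put $\nu:=\eps/\det\rho$. Each faithful character of $\mu_N$ occurs once in the Lie algebra of $P_t$, so $\rho$ has the Hodge--Tate weights of an elliptic curve at every embedding. Thus $\nu$ has all its Hodge--Tate weights zero, and so it has finite order. Its values are roots of unity of $\mathcal O$, so $\nu$ lies in a computable finite set.

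Fix a complex conjugation $\sigma\in G_L$, so that $G_L=G_M\rtimes\langle\sigma\rangle$. The module $W'$ is both the $\sigma$-conjugate of $W$ and its twisted dual, whence $\nu^\sigma=\nu^{-1}$. So $\nu$ defines a dihedral projective representation of $G_L$. By Tate's theorem \cite[\S6]{serre} this lifts to a linear representation with finite image. The restriction of the lift to $G_M$ provides a finite-order character $\psi$ with
$$\psi/\psi^\sigma=\nu.$$
For each possible $\nu$ we find one such $\psi$ by search.

For any complex conjugation $\sigma'\in G_L$ and any $w_1,w_2\in W$, we have
$$w_1\wedge\iota\sigma'w_2=e(w_1,\sigma'w_2)=-e(\sigma'w_1,w_2)=e(w_2,\sigma'w_1)=w_2\wedge\iota\sigma'w_1.$$
This says that $\iota\sigma'|_W$ has trace zero. In particular some unit multiple $I$ of $\iota\sigma|_W$ satisfies $I^2=1$. The definition of $\iota$ gives $\iota\circ g=\nu(g)\cdot g\circ\iota$ for $g\in G_M$, and hence
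$$I\rho(g)I^{-1}=\nu(\sigma g\sigma)\rho(\sigma g\sigma).$$
It follows that $r|_{G_M}:=\psi\otimes\rho$ and $r(\sigma):=I$ define a representation $r:G_L\to\GL_2(\overline\Z_\ell)$. It lifts $\varrho_t$ and has weight two. By the trace computation it is totally odd.

\medskip\noindent\emph{Step 2: modularity.} The reduction $\rbar$ takes values in $\GL_2$ of a computable finite field, and is unramified outside a computable set. So it lies in a computable finite list.

It is irreducible on $G_{L_v}$. Since $-\ell\equiv1\pmod{8p}$ is a square in $\Q_p$, it is irreducible on $G_{L(\sqrt{-\ell})}$. The extension $L(\mu_\ell)/L(\sqrt{-\ell})$ is cyclic of odd degree, so by Clifford theory $\rbar$ remains irreducible on $G_{L(\mu_\ell)}$. By Theorem \ref{modularity} and the comment following it, $r$ becomes modular over one of a computable finite list of totally real Galois extensions $L'/L$.

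Let $L''$ be the decomposition field of a place of $L'$ above $v$. Then $L'/L''$ is solvable and $r|_{G_{L'}}$ is irreducible. By solvable descent (Langlands \cite{langlands}; see Section 1 of \cite{blght}), $r|_{G_{L''}}$ is attached to a cuspidal automorphic representation $\pi$ of parallel weight two. The field $L''$ has a place $v''$ with $L''_{v''}=L_v$.

We now use local--global compatibility (Carayol \cite{carayol}, Taylor \cite{taylor-hilbert}, and Saito \cite{saito} above $\ell$). Since $r$ is irreducible at $v''$, the component $\pi_{v''}$ is supercuspidal. Moreover $r$ becomes semistable everywhere once we adjoin $\mu_N$, the $12$-torsion of $P_t$, and the field cut out by $\psi$. This is an extension of bounded degree, and $r$ ramifies only in a known set. So the conductor of $\pi$ divides a computable ideal.

\medskip\noindent\emph{Step 3: the height bound.} Let $B/L''$ be a quaternion algebra which is split at exactly one real place, and at all finite places other than $v''$. By the Jacquet--Langlands correspondence $\pi$ transfers to $B^\times$. Hence, by \cite{carayol}, a finite-order twist of $r|_{G_{L''}}$ occurs in the Tate module of the Jacobian of a Shimura curve for $B$ of computable level.

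Let $J$ be the product of the Jacobians of the curves supplied by Lemma \ref{shimura}, taken over the finitely many possibilities for $L''$ and $v''$. Let $P'\subseteq P_t$ be the sum of the images of all homomorphisms $J\to P_t$ over $\Qbar$. By Faltings' isogeny and semisimplicity theorems, $W\subseteq T_\ell(P')\otimes\Qbar_\ell$. But $P'$ is stable under $\mu_N$, so $H_1(P',\Q)$ has dimension $2$ over $E$. Thus $P'=P_t$, and $P_t$ is a quotient of $J^{\dim P_t}$.

The quotient of $X_t$ by $y\mapsto-y$ is birational to $y_1^{N/2}=(x-1)(x-t)$. Over $\Qbar$ its Jacobian $J_0$ does not depend on $t$. A character of $\mu_N$ which is nontrivial on $-1$ is faithful, except for the quadratic character when $N=2q$, and that one corresponds to a quotient of genus zero. So $\Jac X_t$ is isogenous to $P_t\times J_0$, and is a geometric isogeny factor of $J^{\dim P_t}\times J_0$. Lemmas \ref{factors} and \ref{reduction and height} now bound $h(t)$. We output all algebraic numbers of degree at most $D$ within that bound.
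\end{proof}

\section{Proof of Theorem \ref{even powers}.}

We know nothing about the $p$-adic position of a solution. The following lemma lets us choose five zeroes of $F$ to suit it.

\begin{lem}\label{ramsey}
Let $p$ be a prime and let $e\geq4$. Then: every set of at least $2p^{512e}$ rational numbers contains a strictly monotone sequence $b_0,\ldots,b_4$ such that
$$\frac{b_{j+1}-b_4}{b_j-b_4}\in p^e\Z_p\cap(\Q_p^\times)^4\qquad(j=0,1,2).$$
\end{lem}

\begin{proof}
Let $B_1$ be a subset of size $2p^{512e}$. Given $B_i$ with at least two elements, let $v_i$ be the least valuation of a difference of its elements. Then $B_i$ meets at most $p^e$ cosets of $p^{v_i+e}\Z_p$. Let $B_{i+1}$ be a largest such intersection. Choose $c_i\in B_i$ with $\ord_p(c_i-b)=v_i$ for $b\in B_{i+1}$. This defines distinct $c_1,\ldots,c_{513}$, and $v_{i+1}\geq v_i+e$.

Since $1+p^4\Z_p$ consists of fourth powers, the class of $c_i-b$ in $\Q_p^\times/(\Q_p^\times)^4$ does not depend on $b\in B_{i+1}$. There are at most $32$ classes, so some $17$ indices share one. By the Erd\H{o}s--Szekeres theorem, five of the corresponding $c_i$ form a monotone subsequence.
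\end{proof}

\begin{proof}[Proof of Theorem \ref{even powers}.]
We may assume that $m=4$, in which case we put $p:=2$, or that $m=2q$, in which case we put $p:=q$. Let $e$ be large in terms of $m$ alone, and put $k(m):=2p^{512e}$. Below, ``small'' means $p$-adically as small as we please once $e$ is large.

Take a proper solution with $Z\neq0$, and put $x:=X/Y$. Choose a rational coordinate $T$ on $\PP^1$ with its pole at $x$, and apply Lemma \ref{ramsey} to the coordinates of the simple rational zeroes of $F$. After translating $T$, and negating it if necessary, we have five zeroes with coordinates
$$b_0>b_1>b_2>b_3>b_4=0,$$
such that $b_1/b_0$, $b_2/b_1$ and $b_3/b_2$ are small fourth powers in $\Q_p$.

The coordinate $T$ depends on $x$, but we use it only to calculate. The functions $\phi$ and $\omega$ below are characterized by sending three zeroes of $F$ to $0,1,\infty$. So they, and all the constants derived from them, belong to a finite list computable from $F$. We choose $S$ as in Lemma \ref{forms}, and enlarge it so that, throughout this list, the M\"obius maps are good and the constants to which we apply Lemmas \ref{contact} and \ref{parameter} are $S$-units.

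\medskip\noindent\emph{First construction.} Let
$$\phi:=\frac{T-b_3}{T-b_1}\cdot\frac{b_0-b_1}{b_0-b_3},\qquad s:=\phi(x)=\frac{b_0-b_1}{b_0-b_3},\qquad c:=\phi(b_2).$$
Then $0<s<1$ and $c<0$. By Lemma \ref{forms}, $s$ is $m$-divisible at $0,1,\infty$ and $c$. Moreover $s-1$ is small, and $|c|_p=|b_2/b_1|_p$. Lemma \ref{parameter} provides $z$ with
\begin{equation}\label{first}
\theta(z)\in\Q_p,\qquad|\theta(z)|_p=\left|\frac{4b_2}{m^2b_1}\right|_p.
\end{equation}

Suppose that $m=2q$. Let $\zeta$ be a primitive $q$-th root of unity, and let $K:=\Q_q(\zeta+\zeta^{-1})$. This field does not contain $\mu_N$. The admissible numbers
$$t:=\theta(z)/\theta(\zeta),\qquad t':=\theta(z)/\theta(-\zeta)$$
are small elements of $K$. Their ratio $t'/t=\theta(\zeta)^2$ has valuation $4$ in $\Q_q(\zeta)$, so it is not a $q$-th power there. By Lemma \ref{local}, one of $t,t'$ is irreducible over $K$.

\medskip\noindent\emph{Second construction.} Suppose now that $m=4$, and put $t:=\theta(z)$. To find a partner for $t$ we extract one more square root. Let
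$$\omega:=\frac{T-b_2}{T-b_1}\cdot\frac{b_0-b_1}{b_0-b_2},$$
so that
\begin{equation}\label{order}
0<\omega(b_3)<\omega(b_4)<\omega(x)<\omega(b_0)=1.
\end{equation}
Here $\omega(x)-1$ is small, and
$$\omega(b_4)=\omega(x)\cdot\frac{b_2}{b_1},\qquad\frac{\omega(b_3)}{\omega(b_4)}=\frac{1-b_3/b_2}{1-b_3/b_1}.$$
So we can choose square roots $y,y_3,y_4\in\Qbar\cap\Q_2$ of $\omega(x),\omega(b_3),\omega(b_4)$ such that $y-1$, $y_4$ and $y_3/y_4-1$ are small. By Lemma \ref{contact}, $y$ lies in $\Q_S$ and is $4$-divisible at $\pm1,\pm y_3,\pm y_4$. Put
$$s':=\frac{y-y_4}{y+y_4}\cdot\frac{1+y_4}{1-y_4},\qquad c':=\frac{y_3-y_4}{y_3+y_4}\cdot\frac{1+y_4}{1-y_4}.$$
Then $s'$ is $4$-divisible at $0,1,\infty$ and $c'$. By \eqref{order}, under every complex embedding $y,y_3,y_4$ are real and $|y_3|<|y_4|<|y|<1$. So $s'\neq1$ is totally positive and $c'$ is totally negative. Finally $s'-1$ is small, and
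$$|c'|_2=\left|\frac{y_3^2-y_4^2}{(y_3+y_4)^2}\right|_2=\left|\frac{b_3}{4b_2}\right|_2.$$
Lemma \ref{parameter} provides a small admissible $t'\in\Q_2$ with $|t'|_2=|b_3/(16b_2)|_2$. Comparing with \eqref{first}, we find that
$$\ord_2(t/t')\equiv2\pmod4.$$

We claim that $t/t'$ is not an eighth power in $\Q_2(\mu_8)$. If it were, its class in $H^1(\Q_2,\mu_8)$ would be inflated from $H^1((\Z/8)^\times,\mu_8)$. That group is killed by $2$, because the central element $3$ acts on it both trivially and as multiplication by $3$. So $(t/t')^2$ would be an eighth power in $\Q_2$, which its valuation forbids. By Lemma \ref{local}, one of $t,t'$ is therefore irreducible over $\Q_2(\sqrt2)$.

\medskip
In both cases we have attached to $x$ an admissible number of bounded degree which lies in the output of Proposition \ref{listing}. By the first part of Lemma \ref{parameter}, we can compute from that output a finite set containing $s$ or $s'$. This gives a finite set containing $x$, and we test each of its elements.
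\end{proof}

\section{Proof of Theorem \ref{squares}.}

A solution of $F(X,Y)=Z^2$ is only $2$-divisible at the zeroes of $F$. A frame lets us manufacture $4$-divisibility, and we then apply the preceding results with $m=4$.

\begin{prop}\label{one arc}
Let $(r_1,r_2,r_3,r_4)$ be a frame of $F$, and let $r_0$ be a further simple rational root of $F(T,1)$. Then: one can list the proper solutions of $F(X,Y)=Z^2$ for which $r_0,r_1,r_2,X/Y,r_3,r_4$ are distinct and in cyclic order on $\PP^1(\R)$.
\end{prop}

\begin{proof}
Put $x:=X/Y$. As before, $S$ is a computable set, large enough for the finitely many constants and M\"obius maps that appear.

\medskip\noindent\emph{Step 1: doubling the divisibility.} For this step we change coordinates so that $r_0=\infty$ and $r_1<r_2<x<r_3<r_4$. By Lemmas \ref{contact} and \ref{forms}, the numbers $\alpha_i:=\sqrt{x-r_i}$ lie in $\Q_S$. As in Carlson's reduction of elliptic integrals \cite{carlson}, put
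$$V_1:=\alpha_1\alpha_2+\alpha_3\alpha_4,\qquad V_2:=\alpha_1\alpha_3+\alpha_2\alpha_4,\qquad V_3:=\alpha_1\alpha_4+\alpha_2\alpha_3.$$
Expanding, we get
$$V_1^2-V_2^2=(r_4-r_1)(r_3-r_2)=:A,\qquad V_1^2-V_3^2=(r_3-r_1)(r_4-r_2)=:B.$$
Here $0<A<B$ and $A/B=k^2$, where $k:=\kappa^2$.

Write $f_1:=(x-r_1)(x-r_2)$ and $f_2:=(x-r_3)(x-r_4)$. Then
\begin{equation}\label{recover}
(V_1^2+f_1-f_2)^2=4V_1^2f_1.
\end{equation}
For each value of $V_1^2$ this is a nontrivial equation for $x$, because the polynomial $f_1$ is not a square and differs from $f_2$. In particular we may assume that $V_1\neq0$.

Under every complex embedding $\alpha_1,\alpha_2$ are real and $\alpha_3,\alpha_4$ are purely imaginary. So $V_1$ is real and $V_2,V_3$ are purely imaginary. Thus $0<V_1^2\leq A<B$, and $V_3\neq0$. Hence $\xi:=V_2/V_3$ is a totally real element of $\Q_S$. It satisfies
\begin{equation}\label{xi}
\xi^2-1=\frac{B-A}{V_3^2},\qquad\xi^2-k^2=\frac{B-A}{B}\cdot\frac{V_1^2}{V_3^2}.
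\end{equation}
The second identity shows that all conjugates of $\xi$ lie in $(-k,k)$, and that $\xi$ is $2$-divisible at $\pm k$.

We claim that $\xi$ is $4$-divisible at $\pm1$. By the first identity it suffices to show that $\ord V_3$ is even whenever it is negative. If it is negative then $x$ is not integral, so all the $\alpha_i$ have the same valuation $-j<0$. Put $V_3':=\alpha_1\alpha_4-\alpha_2\alpha_3$. Both $V_3$ and $V_3'$ have valuation at least $-2j$, and their sum has valuation exactly $-2j$. Their product is a polynomial in $x$ of degree at most one, so it has valuation at least $-2j$. Therefore one of $V_3,V_3'$ has valuation $-2j$ and the other is integral. This proves the claim.

\medskip\noindent\emph{Step 2: the completion at $p$.} Let $p$ be the prime of the frame. We have $\xi=(\beta+\beta')/(1+\beta\beta')$, where $\beta:=\alpha_1/\alpha_2$ and $\beta':=\alpha_4/\alpha_3$. The squares of $\beta$ and $\beta'$ are cross-ratios, so in the original coordinate
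$$\beta^2=\frac{(x-r_1)(r_0-r_2)}{(x-r_2)(r_0-r_1)},\qquad\beta'^2=\frac{(x-r_4)(r_0-r_3)}{(x-r_3)(r_0-r_4)}.$$
Since $H(r_0)=0$, the point $r_0$ is congruent to neither $r_1$ nor $r_3$ modulo $p$.

If $x\not\equiv r_1$, then $\beta^2\equiv1$ and so $\beta\in\Q_p$. If $x\equiv r_1$, then $p\nmid Y$ and $\ord_pF(x,1)$ is even. The third condition of Definition \ref{frame} then shows that $\ord_p\beta^2$ is odd. The same applies to $\beta'$ and $r_3$. As $x$ is not congruent to both $r_1$ and $r_3$, the field $K:=\Q_p(\beta,\beta')$ is either $\Q_p$ or a ramified quadratic extension of it. Since $p\equiv7\pmod8$, it contains $\sqrt2$ but not $\mu_8$.

Everything proved about $\xi$ also holds for $-\xi$. So we may assume that $\xi\not\equiv-1$ modulo the maximal ideal of $K$.

\medskip\noindent\emph{Step 3: the parameter.} Put $k_1:=2\kappa/(1+\kappa^2)$, a rational number in $(0,1)$. The M\"obius map
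$$T\mapsto\frac{2(T+k)}{(1+k)(T+1)}=1+\frac{1-k}{1+k}\cdot\frac{T-1}{T+1}$$
sends $-k,-1,1,k$ to $0,\infty,1,k_1^2$, and sends the interval $(-k,k)$ onto $(0,k_1^2)$. Let $\eta$ be a square root of the image of $\xi$. Then $\eta$ is totally real, with all conjugates in $(-k_1,k_1)$. By Lemma \ref{contact} it lies in $\Q_S$, is $4$-divisible at $\pm1$, and is $2$-divisible at $\pm k_1$ and at $\infty$. Since $k\equiv1$ and $\xi\not\equiv-1$, we have $\eta^2\equiv1$ in $K$. We choose the root with $\eta\equiv-1$, which lies in $K$.

Now put
$$s:=\frac{k_1-\eta}{k_1+1},\qquad c:=\frac{k_1-1}{k_1+1}=-\left(\frac{1-\kappa}{1+\kappa}\right)^2.$$
The map $\eta\mapsto s$ sends $k_1,\infty,-1,1$ to $0,\infty,1,c$. So $s$ is $2$-divisible at $0$ and $\infty$, and $4$-divisible at $1$ and $c$. Also $s\neq1$ is totally positive and $c<0$. In $K$ we have $s\equiv1$ and $c\equiv0$. Lemma \ref{parameter} therefore provides an admissible $t\in K$ of bounded degree with $|t|_p=|c|_p$.

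By the first two conditions of Definition \ref{frame}, $\ord_p(1-\kappa)=\ord_p(1-\kappa^4)$ is odd. So the normalized valuation of $t$ in $K$ is twice or four times a positive odd number, and is not divisible by $8$. By Lemma \ref{local}, $t$ is irreducible over $K$.

Thus $t$ lies in the output of Proposition \ref{listing}. From that output we compute, in turn, finite sets containing $s$, $\eta$ and $\xi$. By \eqref{xi} and \eqref{recover} we then compute finite sets containing $V_1^2=V_3^2+B$ and $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{squares}.]
The solutions with $YZ=0$ are easily listed. For the others $F(x,1)>0$, since $\deg F$ is even. So $x$ lies in one of the intervals $(a_1,a_3)$, $(a_3,a_4)$, $(a_4,a_6)$. Note that if $(r_1,r_2,r_3,r_4)$ is a frame then so is $(r_3,r_4,r_1,r_2)$. We may therefore apply Proposition \ref{one arc} with $(r_0;r_1,r_2,r_3,r_4)$ equal to, respectively,
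$$(a_5;a_6,a_1,a_3,a_4),\qquad(a_6;a_2,a_3,a_4,a_5),\qquad(a_2;a_3,a_4,a_6,a_1).$$
This lists the solutions in each of the three intervals.
\end{proof}

\section{Proof of Corollary \ref{density}.}

\begin{proof}[Proof of Corollary \ref{density}.]
The equations
$$[a_6,a_1,a_3,a_4]=\kappa^4,\qquad[a_2,a_3,a_4,a_5]=\kappa'^4$$
express $a_1$ and $a_2$ rationally in terms of $(a_3,a_4,a_5,a_6,\kappa,\kappa')$. They define a dominant rational map from this affine $6$-space to the space of sextuples $(a_1,\ldots,a_6)$. Put $p:=7$ and $p':=23$. We choose a point of the source over each of $\R$, $\Q_p$ and $\Q_{p'}$.
\begin{itemize}
\item Over $\R$, take any increasing sextuple, with $\kappa,\kappa'>0$.
\item Over $\Q_p$, take $(a_1,\ldots,a_6)=(1+p,\,2,\,0,\,-6p^4,\,3,\,1)$. The first cross-ratio is $1$ modulo $p$, and we take its fourth root $\kappa\equiv1$. The second is $p^4/(1+3p^4)$, which is a fourth power. Here $(a_1-a_6)(a_4-a_3)$ has valuation $5$.
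\item Over $\Q_{p'}$, take $(a_1,\ldots,a_6)=(2+p',\,p',\,0,\,1,\,1+p'^2,\,2)$. Both cross-ratios are $1$ modulo $p'$, and we take $\kappa\equiv\kappa'\equiv1$. Here $(a_3-a_2)(a_5-a_4)$ has valuation $3$.
\end{itemize}
By weak approximation, the rational points close to all three are Zariski dense. Hence so are the resulting rational sextuples. For such a sextuple put
$$F:=-pp'd\cdot G(X,Y)\prod_{i=1}^6(X-a_iY).$$
Here $d$ is any positive integer prime to $pp'$ which clears the denominators, and $G$ is any positive definite integral form of degree $2g-4$ congruent to $Y^{2g-4}$ modulo $pp'$. Such $G$ are Zariski dense among the forms of their degree.

By construction $(a_6,a_1,a_3,a_4)$ is a frame of $F$ at $p$, and $(a_2,a_3,a_4,a_5)$ is a frame of $F$ at $p'$. Also $F(T,1)<0$ outside $[a_1,a_6]$. So these forms are framed. They are Zariski dense, because multiplication of forms is a dominant map. For squarefree $F$, the proper solutions of $F(X,Y)=Z^2$ give all the rational points of the associated curve of genus $g$, and Theorem \ref{squares} applies.
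\end{proof}

\renewcommand{\refname}{References.}

\end{document}
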